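\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Directed Low-Diameter Decompositions Fail at Constant Stretch}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a directed low-diameter decomposition with separation and constant stretch $\sigma$ can guarantee each vertex a clustering probability of only $\frac1n\exp((\log n)^{1-\Theta(1/\sigma)})$, whereas undirected graphs admit $n^{-O(1/\sigma)}$. The proof constructs directed graphs of any constant girth in which every acyclic vertex set has size $n^{o(1)}$. These graphs also disprove the Harutyunyan--McDiarmid conjecture, and the multicolor Erd\H{o}s--Hajnal conjecture for every number $q\ge3$ of colors.
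\end{abstract}

\section{Introduction}

We consider directed low-diameter decompositions (LDDs) whose diameter is only a small multiple of the distances they must respect. Given a separation $d>0$ and a stretch $\sigma$, the task is to choose a random sequence of disjoint vertex sets, called clusters, such that (1)~every cluster has weak diameter at most $\sigma d$, and (2)~$\dist(u,v)>d$ whenever $u$ lies in a later cluster than $v$. Vertices may be left unclustered. Let $p(n,\sigma)$ be the largest $p$ such that, on every $n$-vertex directed graph and for every $d$, each vertex can be clustered with probability at least $p$. Choosing one random vertex as the only cluster gives $p(n,\sigma)\ge1/n$.

On \emph{undirected} graphs, the corresponding probability is $n^{-O(1/\sigma)}$, already for constant $\sigma$~\cite{AP90,LS93}. This tradeoff underlies spanners, distance oracles and neighborhood covers of constant stretch. Directed LDDs came to prominence through the negative-weight shortest paths algorithm of Bernstein, Nanongkai, and Wulff-Nilsen~\cite{BNW22}. Building on Seymour~\cite{Sey95}, Bringmann, Fischer, Haeupler, and Latypov~\cite{BFHL25} showed how to cut an edge of weight $d$ with probability $O(\log n\log\log n)/\sigma$, and Li~\cite{Li25} and Li, Mowry, and Rao~\cite{LMR25} gave simpler and faster algorithms. Such a guarantee is vacuous when the stretch is sub-logarithmic. To reach that range, Haeupler, Hlad\'ik, Wang, and Zhang~\cite{HHWZ25} introduced the separated decompositions defined above, and adapted Li's algorithm to prove $p(n,\sigma)\ge n^{-O(\log\log n)/\sigma}$. Their bound beats $1/n$ only when $\sigma=\Omega(\log\log n)$. This leaves the question of whether a large constant stretch achieves probability $n^{-\epsilon}$, as it does on undirected graphs.

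We show that it does not. No constant stretch achieves even $n^{-0.99}$, and we determine how much can be gained over the trivial bound.

\begin{theorem}\label{thm:ldd}
For all sufficiently large $n$ and all $4\le\sigma\le\frac{\log\log n}{20\log\log\log n}$,
\[
\frac1{2n}\cdot e^{\frac14(\ln n)^{1-3/\sigma}}\;\le\;p(n,\sigma)\;\le\;\frac1n\cdot2^{(\log n)^{1-1/(8\sigma)}}.
\]
In particular, $p(n,\sigma)=n^{-1+o(1)}$ throughout this range.
\end{theorem}

Thus the stretch $\Omega(\log\log n)$ needed in~\cite{HHWZ25} is necessary up to a $\log\log\log n$ factor. The upper bound comes from the following graphs, which are the main result of the paper. Write $a(G)$ for the size of a largest vertex set that induces an acyclic subgraph of $G$.

\begin{theorem}\label{thm:acyclic}
For all integers $g\ge3$ and $n\ge4$, there is an $n$-vertex directed graph $G$ with no directed cycle of length at most $g$ such that
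\[
\log a(G)\le90g^2\left(\frac{\log\log n}{\log n}\right)^{1/(2g-3)}\log n.
\]
\end{theorem}

For comparison, random directed graphs without short cycles have acyclic sets of size $n^{1-\Theta(1/g)}$. We know of no earlier construction with $a(G)=n^{o(1)}$, even for $g=3$, and none was expected to exist. As a strengthening of the Erd\H{o}s--Hajnal conjecture, Harutyunyan and McDiarmid conjectured that for every tournament $H$, every $H$-free oriented graph has an acyclic set of size $n^{\epsilon(H)}$; see Harutyunyan, Le, Newman, and Thomass\'e~\cite{HLNT19}, who single out the directed triangle as the first open case. Theorem~\ref{thm:acyclic} with $g=3$ refutes this conjecture for every non-transitive $H$.

The same graphs refute a conjecture of Erd\H{o}s and Hajnal themselves~\cite{EH89}. Fix a coloring $H$ of the edges of a complete graph with $q$ colors. The \emph{multicolor Erd\H{o}s--Hajnal conjecture} asserts that every $q$-coloring of the edges of $K_n$ with no copy of $H$ has a set of $n^{\epsilon(H)}$ vertices whose edges miss some color. Erd\H{o}s and Hajnal proved the weaker bound $2^{\Omega(\sqrt{\log n})}$, and Fox, Grinshpun, and Pach~\cite{FGP15} determined the answer when $q=3$ and $H$ is the rainbow triangle.

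\begin{theorem}\label{thm:colors}
For every $q\ge3$, there is a $q$-coloring $H$ of the edges of a complete graph with the following property. For all $n\ge4$, some $q$-coloring of the edges of $K_n$ contains no copy of $H$, and every vertex set that misses a color has size $2^{O_q((\log n)^{2/3}(\log\log n)^{1/3})}$.
\end{theorem}

Our method needs a third color, and it says nothing about the classical case $q=2$. We also do not close the gap between the exponents $1/2$ and $2/3$ above, or the $\log\log\log n$ gap in the stretch.

\subsection{Preliminaries}

We write $\log$ for the base-2 logarithm. Directed graphs have no loops and non-negative edge weights, which equal $1$ unless stated otherwise. The \emph{weak diameter} of a vertex set is the largest value of $\dist(u,v)$ over its ordered pairs, with distances measured in the whole graph. The \emph{girth} is the least number of edges on a directed cycle. A vertex set is acyclic exactly when it has a linear order in which all induced edges point forward. The \emph{exponent} of a graph $G$ on $n\ge2$ vertices is $\rho(G)=\log a(G)/\log n$.

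Vectors in $\{0,1\}^t$ are added modulo 2, and $|z|$ is the Hamming weight of $z$. The \emph{density} of $Z\subseteq\{0,1\}^t$ is $|Z|/2^t$. We use McDiarmid's inequality~\cite{McD89}: if flipping one bit changes $f\colon\{0,1\}^t\to\mathbb R$ by at most 1, then for uniform $z$ and $\lambda\ge0$, each of the events $f(z)\ge\E f+\lambda$ and $f(z)\le\E f-\lambda$ has probability at most $e^{-2\lambda^2/t}$. It has the following standard consequence.

\begin{lemma}\label{lem:close}
If $X,Y\subseteq\{0,1\}^t$ both have density at least $\epsilon>0$, then some $x\in X$ and $y\in Y$ satisfy $|x+y|\le\sqrt{2t\ln(1/\epsilon)}$.
\end{lemma}
\begin{proof}
Let $f(z)$ be the Hamming distance from $z$ to $X$, and let $\lambda=\sqrt{t\ln(1/\epsilon)/2}$. Since $f$ vanishes on $X$, the lower tail bound gives $\E f\le\lambda$. The upper tail bound gives $\min_{y\in Y}f(y)\le\E f+\lambda$.
\end{proof}

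\subsection{Our Techniques}

We start from a random tournament, which has girth 3 and a tiny exponent, and raise the girth by one at a time. Each step begins with a lexicographic power of the current graph $B$. Its vertices are strings of vertices of $B$, and the edge between two strings is decided by $B$ at the first position where they differ. This product is a standard tool around the Erd\H{o}s--Hajnal conjecture~\cite{APS01}. It preserves both the girth and the exponent, so our task is to delete enough edges to destroy its shortest cycles while barely increasing the exponent. Two ideas make this possible.

\paragraph{Shifts that dense sets cannot avoid.}
We give every edge of $B$ a random \emph{shift} in a Hamming cube, and give every string a \emph{label} in that cube for each position. An edge survives only if the labels of its endpoints differ by approximately its shift. The shifts around a shortest cycle add up to a long vector, so no such cycle survives. This resembles the use of random lifts to remove short cycles~\cite{AL02}, except that we tolerate an error in the shift. By concentration of measure, the error is enough to leave an edge between any two groups of strings with dense label sets. Concentration is used in a similar spirit in the Bollob\'as--Erd\H{o}s graph~\cite{BE76}.

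\paragraph{Labels that are not part of the vertex.}
The labels must be much longer than a symbol of $B$, and storing them in the strings would ruin the exponent. Instead, we draw them at random, independently for each string and position, so they add no vertices. View an acyclic set as a tree of prefixes. It can branch widely at a position only by confining the labels for that position to sparse sets. This shrinks the supply of usable strings by a much larger factor than the branching gains. Since the labels at different positions are independent, these losses multiply, and wide branching is affordable at only a small fraction of the positions.

\section{Main Construction}\label{sec:step}

This section performs a single step. Fix an integer $g\ge3$ and a parameter $0<\delta\le1/10$. We assume that we are given a directed graph $B$ of girth at least $g$ on a vertex set $\Sigma$ of size $N\ge2^{2/\delta}$, and we explain in Section~\ref{sec:iterate} where it comes from. The goal is a graph of girth greater than $g$ and exponent at most $\rho(B)+3\delta$.

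\begin{construction}\label{con:main}
Let $m\ge200g^2/\delta^2$ be an integer, and let $t=\lceil192g^2(\log N)/\delta\rceil$.
\begin{enumerate}
\item For each edge $e$ of $B$, choose a shift $v_e\in\{0,1\}^t$ as in Lemma~\ref{lem:shifts}.
\item For each string $x\in\Sigma^m$ and each position $b\in\{1,\ldots,m\}$, choose a label $z_b(x)\in\{0,1\}^t$ as in Lemma~\ref{lem:labels}.
\item Let $G$ have vertex set $\Sigma^m$. For distinct strings $x,y$, let $b$ be the first position with $x_b\ne y_b$. Include the edge $(x,y)$, and call $b$ its \emph{level}, if
 \begin{enumerate}
 \item $e=(x_b,y_b)$ is an edge of $B$, and
 \item $|z_b(x)+z_b(y)+v_e|\le t/(4g)$.\label{step:close}
 \end{enumerate}
\end{enumerate}
\end{construction}

\begin{remark}\label{rem:eps}
Throughout the section, let $\epsilon=e^{-t/(32g^2)}$. Then $\sqrt{2t\ln(1/\epsilon)}=t/(4g)$, so the bound in Lemma~\ref{lem:close} is the threshold in step~\ref{step:close}. Our choice of $t$ also gives $\epsilon\le N^{-6/\delta}$.
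\end{remark}

\begin{remark}
An edge of level greater than $b$ may change the label $z_b$ arbitrarily, which is why one step adds only one to the girth. The step has no undirected analogue, because an undirected edge of $B$ can be crossed and then crossed back.
\end{remark}

\begin{lemma}\label{lem:shifts}
The shifts can be chosen so that $|\sum_{e\in C}v_e|>t/4$ for every directed cycle $C$ of length $g$ in $B$.
\end{lemma}
\begin{proof}
Choose them independently and uniformly. For a fixed cycle the sum is uniform, so it has weight at most $t/4$ with probability at most $e^{-t/8}$. There are at most $N^g$ cycles, and $N^ge^{-t/8}<1$ since $t>8g\ln N$.
\end{proof}

\begin{lemma}\label{lem:girth}
For any choice of labels, $G$ has girth greater than $g$.
\end{lemma}
\begin{proof}
Suppose that $G$ has a cycle of length at most $g$, and let $b$ be the smallest level of an edge on it. Edges of level greater than $b$ do not change the $b$-th symbol, so the edges of level $b$ trace a nonempty closed walk in $B$. Since $B$ has girth at least $g$, this walk has exactly $g$ edges and is a cycle $C$ of $B$. In particular, every edge of our cycle has level $b$.

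Add the vectors $z_b(x)+z_b(y)+v_e$ over its $g$ edges. Each label appears twice and cancels, leaving $\sum_{e\in C}v_e$. By step~\ref{step:close} this sum has weight at most $g\cdot t/(4g)=t/4$, contradicting Lemma~\ref{lem:shifts}.
\end{proof}

We now turn to acyclic sets. Given $S\subseteq\Sigma^m$ and a prefix $u\in\Sigma^b$, let $S_u$ be the set of strings in $S$ that begin with $u$. Relative to $S$, each prefix $u$ of length $1\le b\le m$ has exactly one of three types:
\begin{itemize}
\item $u$ is \emph{light} if $|S_u|<2^t$.
\item $u$ is \emph{concentrated} if it is not light, and some set $Z_u\subseteq\{0,1\}^t$ of density less than $\epsilon$ contains $z_b(x)$ for at least half of the strings $x\in S_u$.
\item $u$ is \emph{spread} otherwise.
\end{itemize}

\begin{lemma}\label{lem:labels}
The labels can be chosen so that every nonempty $S\subseteq\Sigma^m$ satisfies
\[
\sum_{u\text{ concentrated}}|S_u|\le\delta m|S|.
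\]
That is, a uniformly random string of $S$ has at most $\delta m$ concentrated prefixes in expectation.
\end{lemma}
\begin{proof}
Choose all labels independently and uniformly. Suppose that a set $S$ of size $s$ violates the inequality. Fix a set $Z_u$ as above for each concentrated prefix, and put $Z_u=\emptyset$ for each spread prefix. Let $Q$ be the set of pairs $(x,b)$ such that $x\in S$, the length-$b$ prefix $u$ of $x$ is not light, and $z_b(x)\in Z_u$. Then $|Q|>\delta ms/2$. Call $S$, $Q$ and the sets $Z_u$ a \emph{witness}.

We count the possible witnesses with $|S|=s$. There are at most $N^{ms}$ choices of $S$ and at most $2^{ms}$ choices of $Q$. The set $S$ alone determines which prefixes are light. At most $s/2^t$ prefixes of each length are not light, and each of them has at most $2^{2^t}$ choices of $Z_u$. So there are at most $2^{ms}$ choices for all the sets $Z_u$ together.

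A fixed witness requires each of $|Q|$ independent labels to land in a prescribed set of density less than $\epsilon$. By Remark~\ref{rem:eps}, this has probability at most $\epsilon^{\delta ms/2}\le N^{-3ms}$. Hence the probability that any violating set exists is at most
\[
\sum_{s\ge1}(4N)^{ms}\cdot N^{-3ms}=\sum_{s\ge1}\left(\frac4{N^2}\right)^{ms}<1.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:spread}
Let $S$ be acyclic in $G$, and let $u\in\Sigma^{b-1}$ for some $1\le b\le m$. There are at most $a(B)$ symbols $\alpha\in\Sigma$ such that the prefix $u\alpha$ is spread.
\end{lemma}
\begin{proof}
Order $S$ by $\prec$ so that all induced edges point forward. Let $A$ be the set of symbols in question. For $\alpha\in A$, let $x^\alpha$ be a median of $S_{u\alpha}$, so that at least half of $S_{u\alpha}$ is $\succeq x^\alpha$ and at least half is $\preceq x^\alpha$.

Consider an edge $e=(\alpha,\beta)$ of $B$ with $\alpha,\beta\in A$, and define
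\[
X=\{z_b(x)+v_e:x\in S_{u\alpha},\ x\succeq x^\alpha\},\qquad
Y=\{z_b(y):y\in S_{u\beta},\ y\preceq x^\beta\}.
\]
Both prefixes are spread, and translation by $v_e$ preserves density, so $X$ and $Y$ have density at least $\epsilon$. By Lemma~\ref{lem:close} and Remark~\ref{rem:eps}, there are $x\in S_{u\alpha}$ and $y\in S_{u\beta}$ with $x\succeq x^\alpha$, $y\preceq x^\beta$ and $|z_b(x)+z_b(y)+v_e|\le t/(4g)$. These strings first differ at position $b$, so $(x,y)$ is an edge of $G$. Therefore
\[
x^\alpha\preceq x\prec y\preceq x^\beta.
\]
Ordering $A$ by its medians thus makes every edge of $B[A]$ point forward, and $A$ is acyclic in $B$.
\end{proof}

\begin{lemma}\label{lem:exponent}
The graph $G$ has exponent $\rho(G)\le\rho(B)+3\delta$.
\end{lemma}
\begin{proof}
Let $S$ be a largest acyclic set. We give each $x\in S$ a weight $w(x)$ by reading its nonempty prefixes in order of length. Start with weight 1. Multiply by $\frac1{3a(B)}$ at each spread prefix and by $\frac1{3N}$ at each concentrated prefix. At the first light prefix, multiply by $\frac1{3N2^t}$ and stop. The process does stop, because $x$ itself is light.

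We claim that for every prefix $u$ that is empty or not light, the products of the factors applied after $u$ sum to at most 1 over $x\in S_u$. Use induction on decreasing length, and split the one-symbol extensions of $u$ by type. There are at most $a(B)$ spread extensions by Lemma~\ref{lem:spread}, and by induction each contributes at most $\frac1{3a(B)}$. There are at most $N$ concentrated extensions, each contributing at most $\frac1{3N}$. There are at most $N$ light extensions, each with fewer than $2^t$ strings. So each type contributes at most $1/3$, which proves the claim. The empty prefix gives $\sum_{x\in S}w(x)\le1$.

Let $c(x)$ be the number of concentrated prefixes of $x$. The weight $w(x)$ has at most $m$ factors, so
\[
\log\frac1{w(x)}\le m\log(3a(B))+(c(x)+1)\log N+t.
\]
Now let $x$ be uniform in $S$. By concavity of the logarithm, $\E\log w(x)\le\log\E w(x)\le-\log|S|$. By Lemma~\ref{lem:labels}, $\E c(x)\le\delta m$. Hence
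\[
\log|S|\le m\log a(B)+m\log3+\delta m\log N+\log N+t.
\]
Dividing by $m\log N$ gives
\[
\rho(G)\le\rho(B)+\frac{\log3}{\log N}+\delta+\frac1m\left(1+\frac t{\log N}\right).
\]
The second term is at most $\delta$ because $\log N\ge2/\delta$. The last term is at most $\delta$ because $1+t/\log N\le192g^2/\delta+2\le200g^2/\delta$.
\end{proof}

\section{Eliminating All Short Cycles}\label{sec:iterate}

Section~\ref{sec:step} assumed a graph $B$ whose girth is already at least $g$. To begin the induction we use a random tournament, following Erd\H{o}s and Moser~\cite{EM64}.

\begin{lemma}\label{lem:base}
Let $0<\delta\le1/10$ and $k=\lceil(4/\delta)\log(1/\delta)\rceil$. There is a directed graph on $2^k$ vertices with girth at least 3 and exponent at most $\delta$.
\end{lemma}
\begin{proof}
Orient each pair of vertices independently at random, so that there are no cycles of length 2. For $s=2k+2$, the expected number of acyclic sets of size $s$ is at most $2^{ks}2^{-s(s-1)/2}=2^{-s/2}<1$. So some tournament has no acyclic set larger than $2k+1\le\delta^{-4}$. Its exponent is at most $4\log(1/\delta)/k\le\delta$.
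\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:acyclic}]
Let $\Lambda=\log n$ and
\[
\delta=15g\left(\frac{\log\Lambda}\Lambda\right)^{1/(2g-3)}.
\]
We must show that $a(G)\le n^{6g\delta}$. If $\delta\ge1/(6g)$, the graph without edges will do, so assume that $\delta<1/(6g)\le1/18$. Let $k$ be as in Lemma~\ref{lem:base}, and let $M=\lceil200g^2/\delta^2\rceil\le(15g/\delta)^2$. Since $1/\delta\le\Lambda$, we have $k\le(5/\delta)\log\Lambda$, and therefore
\begin{equation}\label{eq:size}
kM^{g-2}\le\log\Lambda\cdot(15g/\delta)^{2g-3}=\Lambda.
\end{equation}

Start from the graph of Lemma~\ref{lem:base}, and apply Construction~\ref{con:main} with cycle lengths $3,4,\ldots,g$ in turn. The condition $N\ge2^{2/\delta}$ holds throughout, since $k\ge2/\delta$. Use $m=M$ in every application but the last. The input to the last application then has $\log N=kM^{g-3}$, and there we use $m=\lceil\Lambda/\log N\rceil$, which is at least $M$ by~\eqref{eq:size}.

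The resulting graph has between $n$ and $nN\le n^2$ vertices. By Lemmas~\ref{lem:girth} and~\ref{lem:exponent}, its girth is greater than $g$ and its exponent is at most $\delta+3\delta(g-2)\le3g\delta$. Any induced subgraph $G$ on $n$ vertices has girth greater than $g$ and satisfies $a(G)\le n^{6g\delta}$.
\end{proof}

\section{Decompositions and Colorings}\label{sec:apply}

It remains to deduce Theorems~\ref{thm:ldd} and~\ref{thm:colors}. Call a sequence of disjoint clusters \emph{valid} if it satisfies conditions (1) and (2) from the introduction.

\paragraph{The upper bound on the clustering probability.}
In a graph of large girth, a valid sequence is no more than an ordered acyclic set.

\begin{lemma}\label{lem:upper}
For $n$ and $\sigma$ as in Theorem~\ref{thm:ldd}, we have $p(n,\sigma)\le2^{(\log n)^{1-1/(8\sigma)}}/n$.
\end{lemma}
\begin{proof}
Let $G$ be the graph of Theorem~\ref{thm:acyclic} for $g=\lfloor2\sigma\rfloor$, and let $d=1$. Two distinct vertices in one cluster would lie on a closed walk of length at most $2\sigma$, so every nonempty cluster is a single vertex. By condition (2), no edge goes from a later cluster to an earlier one. The clustered vertices therefore form an acyclic set, and some vertex is clustered with probability at most $a(G)/n$.

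Let $\Lambda=\log n$. Since $g\le\log\Lambda/(10\log\log\Lambda)$, we have $90g^2\le(\log\Lambda)^2$ and $\Lambda^{1/(4g)}\ge(\log\Lambda)^{5/2}$. Theorem~\ref{thm:acyclic} then gives
\[
\log a(G)\le(\log\Lambda)^{7/3}\Lambda^{1-1/(2g)}\le\Lambda^{1-1/(4g)}\le\Lambda^{1-1/(8\sigma)}.\qedhere
\]
\end{proof}

\paragraph{The lower bound on the clustering probability.}
Here we use Seymour's ball-growing argument~\cite{Sey95}, with parameters suited to a small number of layers. Fix a weighted directed graph, a separation $d$, and an integer $r$ with $2\le r\le\sigma/2$. For integers $s\ge2$, let $\theta(s)=\frac14(\ln s)^{-1/r}$. This function is decreasing and is always less than $1/3$.

\begin{lemma}\label{lem:grow}
For every set $U$ of $s\ge2$ vertices, some valid sequence of clusters inside $U$ covers at least $s^{\theta(s)}$ vertices.
\end{lemma}
\begin{proof}
Let $\theta=\theta(s)$. By induction, every proper subset of $U$ of size $s'$ has a valid sequence covering at least $(s')^\theta$ vertices, where the cases $s'\le1$ are trivial. Fix $v\in U$. Let $U_i=\{x\in U:\dist(v,x)\le id\}$ and $\mu_i=|U_i|/s$.

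Suppose first that $\mu_{i+1}<\mu_i^\theta$ for some $0\le i<r$. Then $U_i$ and $U\setminus U_{i+1}$ are disjoint proper subsets of $U$, and every vertex of the second is at distance greater than $d$ from every vertex of the first. List the clusters for $U\setminus U_{i+1}$, followed by those for $U_i$. This sequence is valid, and the number of vertices it covers is at least
\[
s^\theta\left((1-\mu_{i+1})^\theta+\mu_i^\theta\right)\ge s^\theta\left(1-\mu_{i+1}+\mu_i^\theta\right)\ge s^\theta.
\]
The same argument applies to the balls of vertices that reach $v$, with the two lists in the opposite order.

Otherwise, $\mu_{i+1}\ge\mu_i^\theta$ for all $0\le i<r$, in both directions. Since $\mu_0\ge1/s$, we get $\mu_r\ge\exp(-\theta^r\ln s)=\exp(-4^{-r})\ge15/16$, in both directions. So at least $7s/8\ge s^\theta$ vertices of $U$ are within distance $rd$ both from $v$ and to $v$. They form a single cluster of weak diameter at most $2rd\le\sigma d$.
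\end{proof}

Now let $\theta=\theta(n)$, and apply Lemma~\ref{lem:grow} repeatedly to the vertices not yet covered. A round that begins with $s\ge1$ such vertices covers at least $s^\theta$ of them, so the number of rounds is at most $\sum_{s=1}^ns^{-\theta}\le2n^{1-\theta}$. The valid sequence from a uniformly random round clusters each vertex with probability at least
\[
\frac{n^\theta}{2n}=\frac1{2n}\cdot e^{\frac14(\ln n)^{1-1/r}}.
\]
For $\sigma\ge4$ we may take $r=\lfloor\sigma/2\rfloor\ge\sigma/3$. Together with Lemma~\ref{lem:upper}, this proves Theorem~\ref{thm:ldd}.

\begin{remark}
With $d=1$ and $\sigma=2r$, Lemma~\ref{lem:grow} shows that every directed graph of girth greater than $2r$ has $\ln a(G)\ge\frac14(\ln n)^{1-1/r}$. So for fixed $g\ge4$, the least possible value of $\log a(G)$ in Theorem~\ref{thm:acyclic} is $(\log n)^{1-\Theta(1/g)}$.
\end{remark}

\paragraph{From directions to colors.}
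Once the vertices are ordered, the direction of an edge can be recorded as a color. The next lemma removes the dependence on the order. It is a simple case of the ordering theorem of R\"odl and Winkler~\cite{RW89}, which was used for a similar purpose in~\cite{APS01}.

\begin{lemma}\label{lem:pattern}
There is a red--blue coloring $H_0$ of the edges of a complete graph such that every linear order of its vertices has a triple $x<y<w$ with $xy$ and $yw$ red and $xw$ blue.
\end{lemma}
\begin{proof}
Color $K_{3h}$ uniformly at random. Fix an order, split it into three consecutive parts of size $h$, and index each part by $\mathbb Z_h$. The $h^2$ triples with indices $(i,j,i+j)$ are edge-disjoint, and each has the required colors with probability $1/8$. So some order has no such triple with probability at most $(3h)!\,(7/8)^{h^2}$, which is less than 1 for large $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:colors}]
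Let red and blue be two of the $q$ colors, and let $H$ be any $q$-coloring that contains $H_0$. In particular, $H$ may use all $q$ colors. Let $G$ be the graph of Theorem~\ref{thm:acyclic} for $g=3$, so that $a=a(G)$ satisfies $\log a=O((\log n)^{2/3}(\log\log n)^{1/3})$. Fix a linear order on its vertices. Color a pair $x<y$ red if $(x,y)$ is an edge and blue if $(y,x)$ is an edge; at most one of these holds. Give each nonadjacent pair one of the other $q-2$ colors, independently and uniformly.

A copy of $H$ would contain a triple as in Lemma~\ref{lem:pattern}, which is a directed triangle $x\to y\to w\to x$ in $G$. So there is no copy of $H$. A set that misses red or blue is acyclic, and has size at most $a$.

For the other colors, note that a set of pairwise adjacent vertices induces a tournament without directed triangles. Such a tournament is acyclic, so the set has size at most $a$. By Tur\'an's theorem, every set of $s\ge2a$ vertices therefore contains at least $\frac s2(\frac sa-1)\ge\frac{s^2}{4a}$ nonadjacent pairs. For $s=\lceil8aq\ln n\rceil$, a fixed set of size $s$ misses a fixed color other than red and blue with probability at most $e^{-s^2/(4aq)}\le n^{-2s}$. Since $qn^s\cdot n^{-2s}<1$, there is an outcome in which every set that misses a color has fewer than $s$ vertices. Finally, $\log s=O_q((\log n)^{2/3}(\log\log n)^{1/3})$.
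\end{proof}

\begin{thebibliography}{HHWZ25}

\bibitem[AL02]{AL02}
Alon Amit and Nathan Linial.
Random graph coverings I: General theory and graph connectivity.
\emph{Combinatorica}, 22(1):1--18, 2002.

\bibitem[AP90]{AP90}
Baruch Awerbuch and David Peleg.
Sparse partitions.
In \emph{FOCS}, pages 503--513, 1990.

\bibitem[APS01]{APS01}
Noga Alon, J\'anos Pach, and J\'ozsef Solymosi.
Ramsey-type theorems with forbidden subgraphs.
\emph{Combinatorica}, 21(2):155--170, 2001.

\bibitem[BE76]{BE76}
B\'ela Bollob\'as and Paul Erd\H{o}s.
On a Ramsey--Tur\'an type problem.
\emph{Journal of Combinatorial Theory, Series B}, 21(2):166--168, 1976.

\bibitem[BFHL25]{BFHL25}
Karl Bringmann, Nick Fischer, Bernhard Haeupler, and Rustam Latypov.
Near-optimal directed low-diameter decompositions.
In \emph{ICALP}, 2025.

\bibitem[BNW22]{BNW22}
Aaron Bernstein, Danupon Nanongkai, and Christian Wulff-Nilsen.
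Negative-weight single-source shortest paths in near-linear time.
In \emph{FOCS}, pages 600--611, 2022.

\bibitem[EH89]{EH89}
Paul Erd\H{o}s and Andr\'as Hajnal.
Ramsey-type theorems.
\emph{Discrete Applied Mathematics}, 25:37--52, 1989.

\bibitem[EM64]{EM64}
Paul Erd\H{o}s and Leo Moser.
On the representation of directed graphs as unions of orderings.
\emph{Publications of the Mathematical Institute of the Hungarian Academy of Sciences}, 9:125--132, 1964.

\bibitem[FGP15]{FGP15}
Jacob Fox, Andrey Grinshpun, and J\'anos Pach.
The Erd\H{o}s--Hajnal conjecture for rainbow triangles.
\emph{Journal of Combinatorial Theory, Series B}, 111:75--125, 2015.

\bibitem[HHWZ25]{HHWZ25}
Bernhard Haeupler, Richard Hlad\'ik, Shengzhe Wang, and Zhijun Zhang.
Stronger directed low-diameter decompositions with sub-logarithmic diameter and separation.
arXiv:2509.24565, 2025.

\bibitem[HLNT19]{HLNT19}
Ararat Harutyunyan, Tien-Nam Le, Alantha Newman, and St\'ephan Thomass\'e.
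Coloring dense digraphs.
\emph{Combinatorica}, 39(5):1021--1053, 2019.

\bibitem[Li25]{Li25}
Jason Li.
Simpler and faster directed low-diameter decompositions.
arXiv:2505.10244, 2025.

\bibitem[LMR25]{LMR25}
Jason Li, Connor Mowry, and Satish Rao.
Faster negative-weight shortest paths and directed low-diameter decompositions.
arXiv:2510.22721, 2025.

\bibitem[LS93]{LS93}
Nathan Linial and Michael Saks.
Low diameter graph decompositions.
\emph{Combinatorica}, 13(4):441--454, 1993.

\bibitem[McD89]{McD89}
Colin McDiarmid.
On the method of bounded differences.
In \emph{Surveys in Combinatorics}, pages 148--188. Cambridge University Press, 1989.

\bibitem[RW89]{RW89}
Vojt\v{e}ch R\"odl and Peter Winkler.
A Ramsey-type theorem for orderings of a graph.
\emph{SIAM Journal on Discrete Mathematics}, 2(3):402--406, 1989.

\bibitem[Sey95]{Sey95}
Paul D. Seymour.
Packing directed circuits fractionally.
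\emph{Combinatorica}, 15(2):281--288, 1995.

\end{thebibliography}

\end{document}
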